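\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Isoperimetric regions in spherical space forms]{Isoperimetric regions in spherical space forms with non-cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in three-dimensional spherical space forms with large non-cyclic fundamental group: the solutions are geodesic balls, tubes about shortest closed geodesics, and their complements. With Viana's theorem on lens spaces, this settles the problem in all but finitely many spherical space forms. We also show that this description fails in the quotient of $\mathbb{S}^3$ by the binary tetrahedral group.
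\end{abstract}
\maketitle

\section{Introduction}

The isoperimetric problem asks for the regions of least boundary area among those of a given volume. In a closed $3$-manifold such regions exist and are bounded by smooth surfaces of constant mean curvature, but they have been identified in few cases, even when the ambient curvature is constant; see the survey \cite{R1}. The simplest candidates are geodesic balls and tubes about closed geodesics, to which one adds slabs in the flat case. The difficulty is to decide whether a surface of higher genus does better.

There has been much recent progress on this question. We mention the work on the cubic flat torus \cite{O}, on rectangular boxes \cite{DLL}, and on the Heisenberg space \cite{EM}. In $T^2\times\mathbb{R}$ the simple candidates are the only solutions for most lattices \cite{HPRR}. For the hexagonal lattice, however, computations of Heller, Heller and Traizet \cite{HHT} give a better competitor of genus two.

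Among spherical space forms, the projective space was treated by Ritor\'e and Ros \cite{RR}. Viana \cite{V2} proved that isoperimetric surfaces are geodesic spheres or flat tori in $L(3,1)$, in $L(3,2)$, and in every lens space $L(p,q)$ with $p$ sufficiently large. All these manifolds have cyclic fundamental group. The remaining space forms make up infinite families of prism, tetrahedral, octahedral and icosahedral type. To our knowledge the problem had not been solved in any of them.

Let $M=\mathbb{S}^3/G$ have sectional curvature one. We write $p=|G|$, $V=2\pi^2/p$ for the volume of $M$, and $\ell$ for the length of a shortest closed geodesic. The isoperimetric profile $I(v)$ is the least perimeter of a set of volume $v$ in $M$. Let $I_0(v)$ be the boundary area of a geodesic ball of volume $v$ in $\mathbb{S}^3$, and put
\[
I_1(v)=2\sqrt{v(\pi\ell-v)},\qquad J(v)=\min\{I_0(v),I_1(v)\}.
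\]
The function $I_1$ gives the boundary area of an embedded tube of volume $v$ about a closed geodesic of length $\ell$. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a spherical space form whose fundamental group is non-cyclic and of order $p\geq 10^9$. Then every isoperimetric region in $M$ is a geodesic ball, a tube about a shortest closed geodesic, or the complement of one of these. Moreover, $I=J$ on $(0,V/2]$.
\end{theorem}

\begin{corollary}\label{cor}
In all but finitely many spherical space forms, every isoperimetric surface is a geodesic sphere or a flat torus. The Cheeger constant of a manifold as in Theorem \ref{main} is $2\sqrt3$, $2\sqrt7$, $2\sqrt{11}$ or $2\sqrt{23}$, according as its type is prism, tetrahedral, octahedral or icosahedral.
\end{corollary}

With no assumption on the order of the group, we solve the problem outside an interval of volumes centered at $V/2$.

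\begin{theorem}\label{window}
Let $M$ be a spherical space form with non-cyclic fundamental group. There is $v_*\in(0,V/2]$ with $V/2-v_*\leq 100\,V/p$ and the following properties.
\begin{enumerate}
\item If $0<v<v_*$, then $I(v)=J(v)$, and every isoperimetric region of volume $v$ is a geodesic ball or a tube about a shortest closed geodesic.
\item If $v_*<v\leq V/2$, then $I(v)<J(v)$, and every isoperimetric region of volume $v$ is bounded by a surface of genus two or three.
\end{enumerate}
\end{theorem}

The second alternative does occur, so the hypothesis on $p$ in Theorem \ref{main} cannot be dropped.

\begin{theorem}\label{tetra}
Let $T^*$ be the binary tetrahedral group and $M=\mathbb{S}^3/T^*$. Then $v_*<V/2$. In particular, $M$ contains isoperimetric surfaces of genus at least two.
\end{theorem}

\begin{remark}
We have not tried to optimize the constant $10^9$, and we do not determine the finite set of exceptions. For instance, we do not know whether it contains the Poincar\'e homology sphere.
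\end{remark}

The non-cyclic case has a feature that lens spaces lack. A tube of volume $V/2$ has positive mean curvature, so the expected profile has a corner at $V/2$. The usual differential inequality for $I$ allows surfaces of higher genus to round off this corner, and Theorem \ref{tetra} shows that they sometimes do. Following \cite{HPRR,R2,V2}, we use that inequality to reduce the problem to the volume $V/2$, where a different argument is needed.

That argument comes from Viana's work on index one minimal surfaces \cite{V1}. There the Rolling Theorem, which provides an embedded collar as wide as the focal distance, shows that a surface of higher genus in a collapsed space form has large curvature somewhere. A blow-up then contradicts the index assumption. We use the collar twice. Pushing the surface into it by a constant amount shows that the smallest radius of curvature is at most about $\ell$, so that $M$ is not collapsed at that scale. Pushing it by an amount proportional to its curvature then produces a set that violates the concavity of $I$. The second deformation is suggested by the test functions of Schoen, Simon and Yau \cite{SSY}. It takes the place of the blow-up, which is why the bound on $p$ is explicit.

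\section{Preliminaries}

\subsection{Isoperimetric regions}
We refer to \cite{BP,Mo,R1} for the standard facts in this subsection. For every $v\in(0,V)$ there is an isoperimetric region $\Omega\subset M$ of volume $v$. Its boundary $\Sigma$ is a smooth embedded surface of constant mean curvature, stable under volume preserving variations. Since the Ricci curvature is positive, $\Sigma$ is connected, and hence so is $\Omega$.

Let $g$ be the genus of $\Sigma$ and $N$ its inner unit normal. We write the principal curvatures as $H\pm\mu$, with $\mu\geq0$ and with the sign convention that $H>0$ for a small ball. Set $W=(1+H^2)|\Sigma|$. The Gauss curvature is $K=1+H^2-\mu^2$, so the Gauss--Bonnet Theorem gives
\begin{equation}\label{GB}
\int_\Sigma\mu^2=W+4\pi(g-1).
\end{equation}
The function $\mu$ is Lipschitz and $\mu^2$ is smooth. The Hopf differential is holomorphic. Hence, if $g\geq1$, then $\mu$ has finitely many zeros, and away from them
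\begin{equation}\label{Simons}
\Delta\log\mu=2K .
\end{equation}

\begin{theorem}[Ritor\'e--Ros \cite{RR}; see also {\cite[Section 2]{V2}}]\label{RR}
Let $\Sigma$ be a closed connected orientable surface of constant mean curvature in a spherical space form, stable under volume preserving variations. Then $g\leq3$. If $g=0$, then $\Sigma$ is totally umbilical. If $g=1$, then $\Sigma$ is flat. If $g=2$ or $3$, then $W\leq2\pi$.
\end{theorem}

The profile $I$ is continuous and concave on $[0,V]$, and it satisfies $I(0)=0$ and $I(V-v)=I(v)$. Let $P(w)$ be the area of the surface parallel to $\Sigma$ that encloses volume $w$, for $w$ near $v$. Then $P\geq I$, with equality at $v$. The variation formulas give $P'(v)=2H$ and $P(v)^2P''(v)=-\int_\Sigma(2+2H^2+2\mu^2)$. Using \eqref{GB}, we obtain
\begin{equation}\label{barrier}
I'_+(v)\leq 2H\leq I'_-(v),\qquad (P^2)''(v)=-8-\frac{16\pi(g-1)}{I(v)} .
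\end{equation}
In particular $H\geq0$ if $v<V/2$. If $v=V/2$, we can arrange that $H\geq0$ by passing to the complement.

\subsection{Spherical space forms}
Let $k$ be the largest order of an element of $G$. An element of order $k'>1$ has no fixed points, so it rotates two orthogonal planes by angles that are non-zero multiples of $2\pi/k'$ modulo $2\pi$. It therefore moves every point by at least $2\pi/k'$. An element of order $k$ generates a group acting freely on a great circle. It follows that
\[
\ell=2\pi/k,\qquad \operatorname{inj}(M)\geq \ell/2,
\]
and that shortest closed geodesics are simple. We set $n=p/k$ and $\tau=\pi\ell=nV$.

From now on $G$ is non-cyclic. After conjugation in $O(4)$ we may assume that $G\subset U(2)$; see \cite[Section 4]{Sc}. Then $G$ permutes the Hopf fibers and induces a finite group $\Gamma$ of rotations of $\mathbb{S}^2$. A subgroup of $G$ with cyclic image in $\Gamma$ preserves a fiber and acts freely on it, so it is cyclic. Thus $\Gamma$ is dihedral, tetrahedral, octahedral or icosahedral, which defines the type of $M$.

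Let $c$ be the order of the kernel of $G\to\Gamma$, and let $m$ be the largest order of an element of $\Gamma$. The preceding observation gives $k=cm$, while $p=c|\Gamma|$. Hence, in the four respective cases,
\begin{equation}\label{n}
n=2,\ 4,\ 6,\ 12,\qquad\text{and}\qquad I_1(V/2)=\sqrt{2n-1}\;V\leq\sqrt{23}\;V .
\end{equation}

\subsection{Balls and tubes}
A ball of radius $\rho$ in $\mathbb{S}^3$ has boundary area $a=4\pi\sin^2\rho$ and volume $v=4\pi\int_0^\rho\sin^2t\,dt$. For $\rho<\pi/2$, inserting the factor $\cos t/\cos\rho\geq1$ in the integral gives
\begin{equation}\label{ball}
v\leq \tfrac13\,a\tan\rho .
\end{equation}
A tube of radius $r$ about a closed geodesic of length $\ell$ has volume $\tau\sin^2r$ and boundary area $\tau\sin2r$, as long as it is embedded. The functions $I_0$ and $I_1$ are concave on $[0,2\pi^2]$ and $[0,\tau]$, respectively. Both are increasing on $[0,V/2]$, and
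\begin{equation}\label{models}
I_0^2\Big(1+\frac{(I_0')^2}{4}\Big)=4\pi I_0,\qquad I_1^2\Big(1+\frac{(I_1')^2}{4}\Big)=\tau^2,\qquad (I_1^2)''=-8 .
\end{equation}

The next lemma is a standard comparison argument; compare \cite{MJ}.

\begin{lemma}\label{upper}
We have $I\leq J$ on $(0,V/2]$.
\end{lemma}
\begin{proof}
Let $Z$ be a point if $j=0$ and a shortest closed geodesic if $j=1$. Let $Z_r$ be its $r$-neighborhood in $M$, and let $w(r)$ be the volume of the corresponding model ball or tube. Denote by $\theta(r)$ the proportion of unit normal vectors to $Z$ whose geodesics realize the distance to $Z$ up to time $r$. Then $\theta\leq1$ is non-increasing, and
\[
|Z_r|=\int_0^r\theta\, w'\geq\theta(r)w(r).
\]
By the coarea formula, $Z_r$ has perimeter $\theta(r)I_j(w(r))$ for almost every $r$. If also $|Z_r|\leq V/2$, then concavity and monotonicity of $I_j$ give
\[
I(|Z_r|)\leq\theta(r) I_j(w(r))\leq I_j(\theta(r) w(r))\leq I_j(|Z_r|).
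\]
The lemma follows by continuity.
\end{proof}

\begin{lemma}\label{transition}
If $0<v\leq V/2$ and $I_0(v)\leq I_1(v)$, then $\tau^2>2\pi I_0(v)$.
\end{lemma}
\begin{proof}
Write $a=I_0(v)=4\pi\sin^2\rho$ with $\rho<\pi/2$. The hypothesis says that $\tau\geq v+a^2/(4v)$. In particular $\tau\geq a$, and we are done if $a>2\pi$. Otherwise $\rho\leq\pi/4$, and \eqref{ball} gives $v\leq\frac13a\tan\rho<a/2$. The function $x+a^2/(4x)$ decreases on $(0,a/2]$, so
\[
\tau\geq a\Big(\frac{\tan\rho}{3}+\frac{3\cot\rho}{4}\Big)=\pi\sin\rho\,\frac{4+5\cos^2\rho}{3\cos\rho}\geq\frac{4\sqrt5}{3}\,\pi\sin\rho .
\]
Hence $\tau^2\geq\frac{80}{9}\pi^2\sin^2\rho>2\pi a$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with the Rolling Theorem. For minimal surfaces in $\mathbb{S}^3$ it is \cite[Proposition 3.1]{V1}, and general versions are due to Howard \cite{Ho}. We include a proof of the one-sided form that we need.

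\begin{proposition}\label{rolling}
Let $\Omega\subset M$ be a smooth domain whose boundary $\Sigma$ has constant mean curvature $H\geq0$. Put $\kappa=\max_\Sigma\mu$ and $\delta=\operatorname{arccot}(H+\kappa)\in(0,\pi/2]$. Then
\[
F:\Sigma\times[0,\delta)\to M,\qquad F(x,t)=\exp_x(tN(x)),
\]
is a diffeomorphism onto its image, and it maps $\Sigma\times(0,\delta)$ into $\Omega$.
\end{proposition}
\begin{proof}
For a fixed $t$, the map $F(\cdot,t)$ stretches the principal directions by the factors
\begin{equation}\label{stretch}
b_\pm(t)=\cos t-H\sin t\pm\mu\sin t ,
\end{equation}
which are positive for $t<\delta$. So $F$ is an immersion. A principal curvature $\cot\alpha$ of $\Sigma$ becomes $\cot(\alpha-t)$ on the parallel surface. Hence, for $0<t<\delta$, the parallel surface has positive mean curvature with respect to $\partial_t$.

Let $t_0>0$ be the supremum of the $t<\delta$ for which $F$ is injective on $\Sigma\times[0,t]$. Then $F$ is injective on $\Sigma\times[0,t_0)$ and maps $\Sigma\times(0,t_0)$ into $\Omega$. Suppose that $t_0<\delta$. By compactness, $F(x_1,t_0)=F(x_2,t_2)$ for some $(x_2,t_2)\neq(x_1,t_0)$ with $t_2\leq t_0$.

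If $t_2<t_0$, then $F$ maps a small neighborhood of $(x_2,t_2)$ onto a neighborhood of its image in $\overline\Omega$. The latter contains $F(x_1,t)$ for $t$ slightly less than $t_0$, which contradicts injectivity. So $t_2=t_0$.

Small neighborhoods of $(x_1,t_0)$ and $(x_2,t_0)$, intersected with $\{t<t_0\}$, have disjoint images. Thus the two sheets of $F(\Sigma\times\{t_0\})$ are tangent and have opposite normals $\partial_t$. Write them as graphs of functions $u_1\leq u_2$ over the common tangent plane, with the normal of the first sheet pointing upward. Positivity of the mean curvatures gives $\Delta u_1>0>\Delta u_2$ at the contact point. This is impossible at a minimum of $u_2-u_1$.
\end{proof}

\begin{lemma}\label{lowgenus}
Let $\Omega$ be an isoperimetric region of volume $v\leq V/2$, with $H\geq0$ and $g\leq1$. Then $I(v)=J(v)$, and $\Omega$ is a geodesic ball or a tube about a shortest closed geodesic.
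\end{lemma}
\begin{proof}
Let $\widetilde\Omega$ be the preimage of $\Omega$ in $\mathbb{S}^3$. By Theorem \ref{RR}, a component of $\partial\widetilde\Omega$ is a round sphere or a product torus. Since $H\geq0$, its inner normal points into a ball of radius $\delta\leq\pi/2$ or into a tube of radius $\delta\leq\pi/4$ about a great circle, where $\delta$ is as in Proposition \ref{rolling}. By that proposition, this ball or tube $D$ is a component of $\widetilde\Omega$. So $\Omega$ is the quotient of $D$ by its stabilizer in $G$.

The stabilizer of a ball fixes the center and is trivial. In this case $I(v)=I_0(v)$. The stabilizer of a tube acts freely on the core, so it is cyclic of order $k'\leq k$. In this case
\[
I(v)=2\sqrt{v(2\pi^2/k'-v)}\geq I_1(v),
\]
with equality only if $k'=k$. Lemma \ref{upper} finishes the proof.
\end{proof}

We can now reduce the problem to a single volume.

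\begin{proof}[Proof of Theorem \ref{window}]
Let $U=\{v\in(0,V/2]:I(v)<J(v)\}$. By Lemma \ref{lowgenus} and Theorem \ref{RR}, every isoperimetric surface with volume in $U$ has genus two or three and satisfies $W\leq2\pi$.

Let $(v_1,v_2)$ be a component of the open set $U\cap(0,V/2)$, and put $u=I^2$. By \eqref{barrier}, $u$ has at each point of this interval a smooth upper support function whose second derivative is at most $-\beta$, where
\[
\beta=8+16\pi/I(V/2).
\]
Hence $u+\beta v^2/2$ is concave on $[v_1,v_2]$. Also $u'\geq0$ there. At the points of $(v_1,v_2)$ where $I$ is differentiable we have $I'=2H$, so
\begin{equation}\label{energy}
\mathcal{E}:=u+\frac{(u')^2}{16}=I\,W\leq2\pi I .
\end{equation}
The inequality passes to the one-sided limits at $v_1$ and $v_2$. It implies that $v_1>0$, for otherwise $u'(v_1+)=0$ and $u'$ would become negative. Since $(u')^2$ is non-increasing and $u''\leq-8$ almost everywhere,
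\[
u'(v_1+)^2-u'(v_2-)^2\geq\int_{v_1}^{v_2}2u'\,(-u'')\geq16\,\big(u(v_2)-u(v_1)\big).
\]
That is,
\begin{equation}\label{monotone}
\mathcal{E}(v_2-)\leq \mathcal{E}(v_1+)\leq 2\pi I(v_1).
\end{equation}

We claim that $v_2\in U$. If not, then $I(v_2)=I_j(v_2)$ for some $j\in\{0,1\}$. As $I\leq I_j$, we get $I'_-(v_2)\geq I_j'(v_2)\geq0$. If $j=0$, then \eqref{models} gives $\mathcal{E}(v_2-)\geq4\pi I(v_2)$, contrary to \eqref{energy}. So $j=1$, and \eqref{models} and \eqref{monotone} give
\begin{equation}\label{tau}
\tau^2\leq2\pi I(v_1).
\end{equation}
The function $u-I_1^2$ is concave on $[v_1,v_2]$, negative in the interior, and zero at $v_2$. It is therefore negative at $v_1$. Since $v_1\notin U$, it follows that $I(v_1)=I_0(v_1)<I_1(v_1)$. Now \eqref{tau} contradicts Lemma \ref{transition}, and the claim is proved.

The claim forces $v_2=V/2$. Thus $U=(v_*,V/2]$ for some $v_*\in(0,V/2]$, where $v_*=V/2$ if $U$ is empty. This proves (2).

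For (1), it is enough by Lemma \ref{lowgenus} to exclude an isoperimetric surface with $g\geq2$ at a volume $v<v_*$. Note that $I=J$ near $v$. If $I_1(v)<I_0(v)$, then $P^2-I_1^2$ has a local minimum at $v$. But its second derivative there is negative, by \eqref{barrier} and \eqref{models}. If $I_0(v)\leq I_1(v)$, then $2H\geq J'_+(v)=I_j'(v)\geq0$ for some $j$ with $I_j(v)=I(v)$. By \eqref{models} and Lemma \ref{transition},
\[
W\geq\min\{4\pi,\ \tau^2/I_0(v)\}>2\pi,
\]
which contradicts Theorem \ref{RR}.

Finally, suppose that $v_*<V/2$. We have $u'(v_*+)\leq4\tau$. Indeed, if $I(v_*)=I_1(v_*)$, this follows from $u\leq I_1^2$. Otherwise $I(v_*)=I_0(v_*)<I_1(v_*)$, and it follows from \eqref{energy} and Lemma \ref{transition}. On $(v_*,V/2)$ the function $u'$ is non-negative and decreases at rate at least $\beta$. So, by \eqref{n},
\[
\frac V2-v_*\leq\frac{4\tau}{\beta}\leq\frac{\ell}{4}\,I(V/2)\leq\frac{6\pi\sqrt{23}}{p}\,V<\frac{100}{p}\,V.\qedhere
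\]
\end{proof}

It remains to exclude higher genus at the volume $V/2$.

\begin{proposition}\label{half}
If $p\geq10^9$, then every isoperimetric region of volume $V/2$ is bounded by a surface of genus at most one.
\end{proposition}

Suppose that $\Omega$ is an isoperimetric region of volume $V/2$ with $g\in\{2,3\}$ and $H\geq0$, and that $p\geq10^9$. Put $a=|\Sigma|$ and $\Lambda=2a/V$, and let $\kappa$, $\delta$, $F$ be as in Proposition \ref{rolling}. Concavity gives $I(w)\geq\Lambda w$ for $w\leq V/2$, with equality at $V/2$. Hence every set $E\subset\Omega$ of finite perimeter satisfies
\begin{equation}\label{cheeger}
a-|\partial E|\leq\Lambda\,|\Omega\setminus E| .
\end{equation}
Concavity and \eqref{barrier} also give $2H\leq\Lambda$. By Lemma \ref{upper} and \eqref{n},
\begin{equation}\label{sizes}
\Lambda^2\leq92,\qquad H^2\leq23,\qquad a<\frac{95}{p}<10^{-7},\qquad \ell\leq\frac{24\pi}{p}<10^{-7}.
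\end{equation}
Moreover, $a^2\leq I_1(V/2)^2=V(2\tau-V)$, so
\begin{equation}\label{La}
\Lambda a<4\pi\ell .
\end{equation}
By \eqref{stretch}, the Jacobian of $F$ satisfies
\begin{equation}\label{jac}
0<b_+b_-=(\cos t-H\sin t)^2-\mu^2\sin^2t\leq1-\mu^2\sin^2t
\end{equation}
for $0\leq t<\delta$. We derive a contradiction from three lemmas.

\begin{lemma}\label{large}
We have $\kappa>10^6$ and $\min\{\ell,\delta\}>0.99/\kappa$.
\end{lemma}
\begin{proof}
For $0<t<\delta$, let $E=\Omega\setminus F(\Sigma\times[0,t])$. By Proposition \ref{rolling}, \eqref{jac} and \eqref{GB},
\[
|\partial E|\leq a-4\pi\sin^2t,\qquad|\Omega\setminus E|\leq at .
\]
Then \eqref{cheeger} and \eqref{La} give $\sin^2t\leq\ell t$.

By \eqref{GB} we have $\kappa^2a\geq4\pi$, so $x=\cot\delta=H+\kappa>1$. Letting $t\to\delta$ and using $\delta\leq\tan\delta$, we obtain
\[
\min\{\ell,\delta\}\geq\sin\delta\cos\delta=\frac{x}{1+x^2}\geq\frac1{x+1}\geq\frac1{\kappa+6}.
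\]
Since $\ell<10^{-7}$, both assertions follow.
\end{proof}

Thus the injectivity radius of $M$ is at least about $1/(2\kappa)$. This allows us to apply the mean value inequality at the scale of the curvature.

\begin{lemma}\label{mean}
We have $\int_\Sigma\mu^4\geq0.46\,\kappa^2$.
\end{lemma}
\begin{proof}
Let $\widetilde\Sigma\subset\mathbb{S}^3\subset\mathbb{R}^4$ be the preimage of $\Sigma$, and choose $x_0\in\widetilde\Sigma$ with $\mu(x_0)=\kappa$. The mean curvature vector $\mathbf{H}=\Delta x$ of $\widetilde\Sigma$ in $\mathbb{R}^4$ has length $2\sqrt{1+H^2}<10$. By \eqref{Simons}, the smooth function $f=\mu^4$ satisfies
\[
\Delta f\geq8Kf\geq-8\kappa^2f .
\]
Put $y=x-x_0$, $D_s=\widetilde\Sigma\cap\{|y|<s\}$ and $m(s)=\int_{D_s}f$. Apply the divergence theorem to the tangential part of $fy$. Together with the coarea formula, it gives for almost every $s$
\begin{align*}
s\,m'(s)&\geq2m(s)+\int_{D_s}\langle\nabla f,y\rangle+\int_{D_s}f\langle\mathbf{H},y\rangle\\
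&=2m(s)+\frac12\int_{D_s}(s^2-|y|^2)\,\Delta f+\int_{D_s}f\langle\mathbf{H},y\rangle\\
&\geq(2-4\kappa^2s^2-10s)\,m(s).
\end{align*}
Since $m$ is non-decreasing and $m(s)/s^2\to\pi\kappa^4$ as $s\to0$, integration yields
\[
m(r)\geq\pi r^2\kappa^4\exp(-2\kappa^2r^2-10r).
\]
Take $r=0.49/\kappa$. The right-hand side is then at least $0.2401\,\pi e^{-0.481}\kappa^2$, which exceeds $0.46\,\kappa^2$. The set $D_r$ lies in a geodesic ball of $\mathbb{S}^3$ of radius less than $0.495/\kappa$. By Lemma \ref{large} this radius is less than $\ell/2$, so $D_r$ projects injectively to $\Sigma$.
\end{proof}

\begin{lemma}\label{push}
We have $\Lambda\int_\Sigma\mu>0.02$.
\end{lemma}
\begin{proof}
Let $\varphi=\mu/(6\kappa^2)$. This function is Lipschitz, and $0\leq\varphi\leq1/(6\kappa)<\delta$ by Lemma \ref{large}. Set
\[
E=\Omega\setminus\{F(x,t):0\leq t\leq\varphi(x)\}.
\]
By Proposition \ref{rolling}, $\partial E$ is the normal graph of $\varphi$. By \eqref{jac},
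\begin{equation}\label{cost}
|\Omega\setminus E|\leq\int_\Sigma\varphi=\frac1{6\kappa^2}\int_\Sigma\mu .
\end{equation}

Evaluate the factors $b_\pm$ at $t=\varphi$. The area element of the graph is at most
\[
\sqrt{b_+^2b_-^2+b_+^2|\nabla\varphi|^2}\leq b_+b_-+\frac{b_+}{2b_-}|\nabla\varphi|^2 .
\]
We have $\varphi<10^{-6}$ and $H<5$, so $\cos\varphi-H\sin\varphi\geq0.999$ and $\sin^2\varphi\geq0.99\,\varphi^2$. Also $\mu\sin\varphi\leq1/6$. Therefore
\[
\frac{b_+}{b_-}\leq\frac{0.999+1/6}{0.999-1/6}<1.41,\qquad b_+b_-\leq1-0.99\,\mu^2\varphi^2,
\]
and consequently
\[
a-|\partial E|\geq\frac1{36\kappa^4}\int_\Sigma\big(0.99\,\mu^4-0.705\,|\nabla\mu|^2\big).
\]
By \eqref{Simons}, $\Delta\mu^2=4K\mu^2+4|\nabla\mu|^2$ away from the finitely many zeros of $\mu$. Integrating over $\Sigma$, we find
\[
\int_\Sigma|\nabla\mu|^2=-\int_\Sigma K\mu^2\leq\int_\Sigma\mu^4 .
\]
Lemma \ref{mean} now gives
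\begin{equation}\label{gain}
a-|\partial E|\geq\frac{0.285}{36\kappa^4}\int_\Sigma\mu^4>\frac{0.13}{36\kappa^2}.
\end{equation}
When \eqref{cost} and \eqref{gain} are inserted in \eqref{cheeger}, the powers of $\kappa$ cancel. We are left with $\Lambda\int_\Sigma\mu>0.13/6>0.02$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
Since $g\leq3$, it follows from \eqref{GB} and \eqref{sizes} that $\int_\Sigma\mu^2\leq24a+8\pi<26$. By Lemma \ref{push} and the Cauchy--Schwarz inequality,
\[
4\cdot10^{-4}<\Lambda^2a\int_\Sigma\mu^2<\frac{92\cdot95\cdot26}{p}<\frac{2.3\cdot10^5}{p}.
\]
This contradicts $p\geq10^9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{half} and Lemma \ref{lowgenus}, the theorem holds at the volume $V/2$. In particular $I(V/2)=J(V/2)$, so $v_*=V/2$. Theorem \ref{window} covers all smaller volumes, and the larger ones follow by taking complements.
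\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Up to isometry, there are finitely many spherical space forms with fundamental group of a given order. So the first assertion follows from Theorem \ref{main} and \cite[Theorem 1.1]{V2}.

By concavity, the Cheeger constant $\inf_{v\leq V/2}I(v)/v$ equals $2I(V/2)/V$. For $p\geq10^9$, a ball of volume $V/2$ has radius $\rho<0.1$. Then \eqref{ball} and \eqref{n} give $I_0(V/2)\geq\frac32V\cot\rho>I_1(V/2)$. Hence the Cheeger constant is $2\sqrt{2n-1}$.
\end{proof}

\section{Proof of Theorem \ref{tetra}}

Regard $\mathbb{S}^3$ as the group of unit quaternions, and let $\psi:\mathbb{S}^3\to SO(3)$ be the double cover. Let $T\subset SO(3)$ be the tetrahedral group, realized as the group of rotations that preserve the polynomial $xyz$. The group $T^*=\psi^{-1}(T)$ acts on $\mathbb{S}^3$ by right multiplication. Here $p=24$, $n=4$ and $V=\pi^2/12$.

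We first check that
\begin{equation}\label{Jbig}
J(V/2)>2\pi/3 .
\end{equation}
Indeed, $I_1(V/2)=\sqrt7\,\pi^2/12>2\pi/3$, because $\sqrt7\,\pi>8$. A ball of radius $\rho<\pi/2$ with boundary area $2\pi/3$ has $\tan\rho=1/\sqrt5$. By \eqref{ball}, its volume is at most $2\pi/(9\sqrt5)<\pi^2/24=V/2$. So $I_0(V/2)>2\pi/3$ as well.

We find a better competitor among the hyperplane sections of a known minimal immersion of $M$ in $\mathbb{S}^6$; see \cite{DZ}. Let $\mathcal{H}$ be the seven-dimensional space of harmonic cubic forms on $\mathbb{R}^3$, with the inner product of $L^2(\mathbb{S}^2)$. Let $f\in\mathcal{H}$ be the multiple of $xyz$ of unit norm, and define
\[
\Phi:M\to\mathbb{S}^6\subset\mathcal{H},\qquad\Phi(q)=f\circ\psi(q)^{-1}.
\]
The pull-back of the metric of $\mathbb{S}^6$ to $\mathbb{S}^3$ is invariant under left translations and under right translations by $T^*$. Since $T$ acts irreducibly on $\mathbb{R}^3$, it is a constant multiple $\lambda g_0$ of the round metric.

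The map $\psi$ sends unit speed one-parameter subgroups to rotations of angular speed two. The Laplacian of $\mathbb{S}^2$ acts on $\mathcal{H}$ as multiplication by $-12$. Hence $3\lambda=|d\Phi|^2=4\cdot12$, so $\lambda=16$.

For a unit vector $e\in\mathcal{H}$, let $\Omega_e=\{\langle\Phi,e\rangle>0\}$ and $\Sigma_e=\{\langle\Phi,e\rangle=0\}$. By Sard's Theorem, zero is a regular value of $\langle\Phi,e\rangle$ for almost every $e$. The Crofton formula \cite{Sa} states that, for a closed $3$-manifold immersed in a unit sphere, the mean area of its equatorial sections is $|\mathbb{S}^2|/|\mathbb{S}^3|=2/\pi$ times its volume. In the metric $16g_0$, areas are multiplied by $16$ and volumes by $64$. So the mean value of $|\Sigma_e|$ in the metric $g_0$ is
\[
\frac{2}{\pi}\cdot\frac{64\,V}{16}=\frac{2\pi}{3}.
\]
We may therefore choose a regular $e$ with $|\Sigma_e|\leq2\pi/3$.

Let $\sigma\in\mathbb{S}^3$ cover the quarter turn about the $z$-axis. This rotation sends $f$ to $-f$. Thus $\sigma$ normalizes $T^*$, and $q\mapsto q\sigma$ descends to an isometry of $M$ with $\Phi(q\sigma)=-\Phi(q)$. This isometry exchanges the two sides of $\Sigma_e$, so $|\Omega_e|=V/2$. By \eqref{Jbig},
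\[
I(V/2)\leq|\Sigma_e|\leq2\pi/3<J(V/2).
\]
It follows from Theorem \ref{window} and the continuity of $I$ that $v_*<V/2$.\qed

\end{document}
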